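\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\prob}{\mathbb P_p}
\newcommand{\e}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\Leb}{\mathcal L}
\newcommand{\HH}{\mathcal H^{d-1}}
\newcommand{\I}{\mathcal I_p}
\newcommand{\giant}{\mathbf C_n}
\newcommand{\cluster}{\mathbf C_\infty}
\newcommand{\Haus}{\mathrm d_H}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{\emph{#1}}}

\begin{document}
\title{Intrinsic isoperimetry of the giant component\\ of supercritical bond percolation in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

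\begin{abstract}
We prove Benjamini's conjecture in every dimension $d\ge2$: the Cheeger constant of the giant component of supercritical bond percolation in $[-n,n]^d$, multiplied by $n$, converges almost surely to a positive constant. For $d\ge3$ this was known only for a modified Cheeger constant. The box may be replaced by a dilate of any bounded Lipschitz domain. The optimal subgraphs, their complements and their edge boundaries approach solutions of a continuum problem in Hausdorff distance. Deviations have probability $O(\exp(-cn^{(d-1)/d}))$, and this exponent is optimal. For the box, when $d=2$ or $p$ is close to one, we compute the limit and classify the continuum optimizers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

The worst bottleneck of a finite graph $G$ is measured by its Cheeger constant
\[
\Phi_G:=\min\left\{\frac{|\pa H|}{|H|}\;:\;0<|H|\le |G|/2\right\},
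\]
where $H$ ranges over vertex sets and $\pa H$ is the set of edges joining $H$ to the rest of $G$. We determine its asymptotics for the giant component of bond percolation.

Fix $d\ge2$ and $p\in(p_c(d),1)$. Under $\prob$, the nearest-neighbor edges of $\Z^d$ are open independently with probability $p$. We write $\cluster$ for the almost surely unique infinite open cluster, and $\theta_p:=\prob(0\in\cluster)$ for its density.

\subsection{The conjecture}
Let $\giant$ be the largest connected component of $\cluster\cap[-n,n]^d$ and put $\Phi_n:=\Phi_{\giant}$. The order of $\Phi_n$ is $n^{-1}$, by work of Benjamini and Mossel \cite{BM}, Mathieu and Remy \cite{MR} and Pete \cite{Pete}, among others.

\begin{conj}[Benjamini]\label{conj}
For $d\ge2$ and $p>p_c(d)$, the sequence $n\Phi_n$ converges almost surely to a deterministic constant in $(0,\infty)$.
\end{conj}

Procaccia and Rosenthal \cite{PR} bounded the variance of the analogous quantity on the torus. Biskup, Louidor, Procaccia and Rosenthal \cite{BLPR} proved convergence in $d=2$ for a modified constant, in which boundaries are counted in all of $\cluster$. For $d\ge3$, Gold \cite{Gold3} treated the modified constant under a stricter volume constraint, and Dembin \cite{Dembin} treated the anchored isoperimetric profile. In these three papers the limit shape is a Wulff crystal, and the walls of the box play no part.

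Conjecture \ref{conj} itself was proved for $d=2$ by Gold \cite{Gold2}, by planar methods. To our knowledge it has remained open for every $d\ge3$.

\subsection{The limiting variational problem}
Let $\Omega\subset\R^d$ be a bounded connected open set with Lipschitz boundary. We discretize it as Cerf and Th\'eret do in \cite{CT}. For open $O\subset\R^d$ put
\[
[O]:=\{v\in\Z^d:\operatorname{dist}_\infty(v,O)<1\},\qquad V_n:=[n\Omega].
\]
From now on $\giant$ is the largest connected component of $\cluster\cap V_n$, with ties broken by any rule, and $\Phi_n$ is its Cheeger constant. For $\Omega=(-1,1)^d$ we have $V_n=[-n,n]^d\cap\Z^d$, so these are exactly the objects of Conjecture \ref{conj}.

For $A\subset V_n$, let $\pa^nA$ be the set of open edges joining $A$ to $V_n\setminus A$. When distances are measured, an edge is identified with its midpoint. Let $\mathcal G_n$ be the family of vertex sets attaining the minimum $\Phi_n$.

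Let $\beta_p$ be the flow constant of the model, a norm on $\R^d$ recalled in Section \ref{sec:norm}. Write $\Leb$ for Lebesgue measure. A set $E$ of finite perimeter in $\Omega$, with reduced boundary $\pa^*E$ and outer normal $\nu_E$, has \emph{surface energy}
\[
\I(E):=\int_{\pa^*E\cap\Omega}\beta_p(\nu_E)\,d\HH .
\]
Thus contact with $\pa\Omega$ is free. Define
\begin{equation}\label{eq:problem}
\vp_p:=\inf\left\{\frac{\I(E)}{\Leb(E)}\;:\;E\subset\Omega,\ 0<\Leb(E)\le\Leb(\Omega)/2\right\},
\end{equation}
and let $\mathcal R_p$ be the family of optimizers, modulo null sets. We write $E^+$ and $E^-$ for the closed supports of $\Leb$ restricted to $E$ and to $\Omega\setminus E$. The \emph{interface} of $E$ is $E^+\cap E^-$.

\subsection{Results}
The first result is a shape theorem. Here $\Haus$ is Hausdorff distance.

\begin{thm}\label{thm:shape}
Let $d\ge2$, $p\in(p_c(d),1)$ and $\e>0$. There are $c_1,c_2>0$ such that the following holds with probability at least $1-c_1\exp(-c_2n^{(d-1)/d})$. For every $G\in\mathcal G_n$ there is $E\in\mathcal R_p$ for which each of
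\begin{equation}\label{eq:four}
\begin{gathered}
\Haus(n^{-1}G,E^+),\qquad \Haus\big(n^{-1}(\giant\setminus G),E^-\big),\\
\Haus(n^{-1}\pa^nG,E^+\cap E^-),\qquad n^{-d}\,|G\,\Delta\,(\giant\cap nE^+)|
\end{gathered}
\end{equation}
is at most $\e$.
\end{thm}

The second result contains Conjecture \ref{conj}.

\begin{thm}\label{thm:asym}
Let $d\ge2$ and $p\in(p_c(d),1)$. Then $\vp_p\in(0,\infty)$, and almost surely
\[
\lim_{n\to\infty}n\Phi_n=\frac{\vp_p}{\theta_p}.
\]
Moreover, for each $\e>0$ there are $c_1,c_2,c_3>0$ such that, for all large $n$,
\begin{align}
\prob\big(|n\Phi_n-\vp_p/\theta_p|>\e\big)&\le c_1\exp(-c_2n^{(d-1)/d}),\label{eq:upperdev}\\
\prob(n\Phi_n<\e)&\ge\exp(-c_3n^{(d-1)/d}).\label{eq:lowerdev}
\end{align}
\end{thm}

For comparison, the error probabilities in \cite{Gold2} are $O(\exp(-c\log^2n))$, and the shape theorems of \cite{Gold3,Dembin} hold in $\ell^1$ only. Whether thin filaments can be excluded when $d\ge3$ is asked in \cite{Gold3} for the modified problem. Theorem \ref{thm:shape} excludes them, in both phases, for the original problem.

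The third result solves \eqref{eq:problem} for the box. Let $\mathcal F_p$ consist of the Lipschitz functions $f:[-1,1]^{d-1}\to[-1,1]$ with integral zero and with $\beta_p(1,\nabla f)=\beta_p(e_1)$ almost everywhere.

\begin{thm}\label{thm:cube}
Let $\Omega=(-1,1)^d$. There is $p_0(d)<1$, with $p_0(2)=p_c(2)$, such that for $p\in(p_0(d),1)$, almost surely,
\[
\lim_{n\to\infty}n\Phi_n=\frac{\beta_p(e_1)}{\theta_p}.
\]
For these $p$, the family $\mathcal R_p$ consists exactly of the sets $\{x\in\Omega:x_1<f(x_2,\dots,x_d)\}$ with $f\in\mathcal F_p$, and their images under the symmetries of the cube.
\end{thm}

In particular half-squares are optimal for every $p>p_c(2)$. This disproves the conjecture of \cite{Gold2} that the planar optimizers are quarter-Wulff shapes or their complements: such sets are symmetric about a diagonal, and a half-square is not. Our planar argument applies to any norm with the symmetries of $\Z^2$, so it covers the norm as defined in \cite{BLPR,Gold2}.

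\subsection{Outline}
Section \ref{sec:norm} recalls $\beta_p$. Section \ref{sec:var} studies \eqref{eq:problem} and proves the deterministic part of Theorem \ref{thm:cube}. Section \ref{sec:iso} proves an isoperimetric inequality valid up to $\pa\Omega$, and deduces that both sides of an optimal cut are thick near each of their points. Section \ref{sec:upper} builds discrete competitors. Section \ref{sec:lower} extracts continuum limits of optimizers and completes the proofs. The percolation inputs are stated in Appendix \ref{sec:app}.

\subsection{Discussion and context}
Matching upper and lower bounds through a continuum problem is the strategy of \cite{BLPR,Gold2,Gold3,Dembin}, and the last two of these also use the flow constant. Related variational limits were found by Braides and Piatnitski \cite{BP} for planar dilute spin systems. For Cheeger cuts of random geometric graphs with diverging degrees, see Garc\'ia Trillos et al.\ \cite{GT} and M\"uller and Penrose \cite{MP}.

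Several of our tools are borrowed. Lemma \ref{lem:glue} is a slicing argument of the kind used by Cerf \cite{Cerf}, and Lemma \ref{lem:liminf} uses the blow-up method of Fonseca and M\"uller \cite{FM}. In the bulk and in boxes, Proposition \ref{prop:iso} goes back to \cite{Pete,BBHK}. We prove it by a Peierls argument in the same spirit, using an idea of Tim\'ar \cite{Timar}. Lemma \ref{lem:growth} is a discrete form of the classical density estimate for almost minimal sets \cite{Maggi}. The construction behind \eqref{eq:lowerdev} adapts a remark in \cite{Pete}. Bonacini and Fiorini \cite{BF} recently solved the anisotropic isoperimetric problem on the two-dimensional torus. The planar value of $\vp_p$ also follows from their work by reflection; we give a short direct proof.

Three ingredients let us go beyond \cite{Gold2,Gold3}. The first is an exploration showing that long open paths do not stay trapped near $\pa\Omega$. The second is a compactness argument based on sprinkling, which needs no contour construction. The third is the use of exact optimality at small scales, which turns weak convergence into uniform convergence.

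\subsection{Open problems}
\emph{(1)} Does Theorem \ref{thm:cube} hold for all $p>p_c(d)$ when $d\ge3$? Symmetry alone cannot decide this. For the $\ell^\infty$-norm on $\R^3$, the plane $x_1+x_2+x_3=0$ bisects $(-1,1)^3$ with energy $3$, while a coordinate plane has energy $4$.

\emph{(2)} Is $\mathcal F_p=\{0\}$? This would follow from strict convexity of $\beta_p$.

\emph{(3)} Identify the rate function for lower deviations of $n\Phi_n$ at speed $n^{(d-1)/d}$.

\subsection*{Conventions}
We write $B(y,r)$ for an open Euclidean ball and $Q(y,r):=y+[-r,r]^d$. The symbol $|\cdot|$ is the Euclidean norm of a vector or the number of lattice points in a set. A subset of $V_n$ is \emph{connected} if its open edges connect it, and the \emph{clusters of $V_n$} are the maximal connected subsets. Constants $c,C,c_1,c_2$ are positive, may change from line to line, and never depend on $n$.

\section{The boundary norm}\label{sec:norm}

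An \emph{oriented cube} is a closed cube $Z\subset\R^d$, not necessarily parallel to the axes, together with a unit normal $\nu$ to one of its faces. If $Z$ has center $a$, put $H_Z:=\{y:(y-a)\cdot\nu\le0\}$. For $S\subset\Z^d$, let $e_{n,Z}(S)$ count the open edges with both endpoints in $nZ$ and exactly one in $S$. Let $\tau_n(Z)$ be the minimum of $e_{n,Z}(S)$ over all $S$ that agree with $nH_Z$ at every vertex of $nZ$ having a neighbor outside $nZ$.

\begin{thm}[Rossignol--Th\'eret, Th\'eret]\label{thm:norm}
There is a norm $\beta_p\le|\cdot|_1$, invariant under permutations and sign changes of the coordinates, with the following property. For each $\e>0$ and each oriented cube $Z$ of side $r$ and normal $\nu$,
\[
\prob\left(\left|\frac{\tau_n(Z)}{(rn)^{d-1}}-\beta_p(\nu)\right|>\e\right)\le c_1\exp(-c_2n^{d-1}).
\]
As $p\to1$, $\beta_p$ tends to $|\cdot|_1$ uniformly on the unit sphere.
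\end{thm}

The norm and the lower deviations come from \cite[Propositions 3.5, 3.7 and Theorem 3.9]{RT1}, and the upper deviations from \cite{Theret}; see also \cite[Section 3]{Dembin}. Continuity in $p$ is proved in \cite{RT2}, and $\beta_1=|\cdot|_1$ by \cite[Lemma 4.1]{RT1}. These papers leave unconstrained the boundary vertices lying exactly on $n\pa H_Z$. This changes $\tau_n(Z)$ by $O(n^{d-2})$.

The next lemma replaces the boundary condition by closeness in volume.

\begin{lem}\label{lem:glue}
Let $Z$ have side $r$, let $\delta\in(0,1/4)$, and let $n$ be large. For every configuration and every $A\subset\Z^d$,
\[
\tau_n(Z)\le e_{n,Z}(A)+C\delta(rn)^{d-1}+\frac{C}{\delta rn}\,|(A\,\Delta\,nH_Z)\cap nZ|,
\]
where $C$ depends only on $d$.
\end{lem}

\begin{proof}
Put $m:=|(A\,\Delta\,nH_Z)\cap nZ|$. Let $Z^s$ be the set of points of $nZ$ at distance at least $s$ from its boundary. The shells $Z^s\setminus Z^{s+2}$, for even $s\in[2,\delta rn]$, are disjoint. One of them therefore contains at most $4m/(\delta rn)$ vertices of $A\,\Delta\,nH_Z$.

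For this $s$, let $S$ agree with $A$ on $Z^s$ and with $nH_Z$ elsewhere. Then $S$ is admissible for $\tau_n(Z)$. An edge counted by $e_{n,Z}(S)$ but not by $e_{n,Z}(A)$ has an endpoint outside $Z^s$. Either it meets $n\pa H_Z$, or its other endpoint is a vertex of $A\,\Delta\,nH_Z$ in the chosen shell. There are at most $C\delta(rn)^{d-1}$ edges of the first kind and $8dm/(\delta rn)$ of the second.
\end{proof}

\section{The variational problem}\label{sec:var}

We use the standard theory of sets of finite perimeter, as in \cite{AFP,Maggi}.

\subsection{Lipschitz domains}
Since $\Omega$ is Lipschitz, there are $\kappa\in(0,1)$, $r_0>0$ and finitely many \emph{charts} $(a,u)$, with $a\in\overline\Omega$ and $|u|=1$, such that the balls $B(a,r_0)$ cover $\overline\Omega$ and
\begin{equation}\label{eq:cone}
B(y+tu,\kappa t)\subset\Omega\qquad\text{for }y\in\overline\Omega\cap B(a,10r_0),\ 0<t\le r_0.
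\end{equation}
In particular, for such $y$ and $t$,
\begin{equation}\label{eq:segment}
y+h(tu+b)\in\Omega\qquad\text{whenever }|b|<\kappa t,\ 0<h\le1.
\end{equation}

Put $\mathsf v(E):=\min\{\Leb(\Omega\cap E),\Leb(\Omega\setminus E)\}$. Because $\I$ is unchanged by complementation, $\vp_p$ is the infimum of $\I(E)/\mathsf v(E)$. The relative isoperimetric inequality gives
\begin{equation}\label{eq:reliso}
\I(E)\ge c\,\mathsf v(E)^{(d-1)/d}.
\end{equation}
A set is \emph{polyhedral} if it is a finite union of closed $d$-simplices.

\begin{lem}\label{lem:exist}
We have $\vp_p\in(0,\infty)$ and $\mathcal R_p\ne\emptyset$. For every $\e>0$ there is a polyhedral $P$ with $\HH(\pa P\cap\pa\Omega)=0$, $\mathsf v(P)>0$ and $\I(P)\le(\vp_p+\e)\mathsf v(P)$.
\end{lem}

\begin{proof}
A small ball shows $\vp_p<\infty$. By \eqref{eq:reliso}, $\vp_p>0$ and volumes along a minimizing sequence stay away from zero. Compactness in $BV(\Omega)$ and lower semicontinuity then give an optimizer $E$.

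Extend $1_E$ to a compactly supported $w\in BV(\R^d)$ with $|Dw|(\pa\Omega)=0$ \cite[Proposition 3.21]{AFP}. Mollify $w$ and interpolate on fine triangulations. By Jensen's inequality this gives compactly supported, continuous, piecewise affine $w_k$ with
\[
w_k\to1_E\text{ in }L^1(\Omega),\qquad\limsup_k\int_\Omega\beta_p(\nabla w_k)\le\I(E).
\]
Fix $\delta\in(0,1/2)$. By the coarea formula, a positive measure set of $t\in(\delta,1-\delta)$ satisfies $\I(\{w_k\ge t\})\le(1-2\delta)^{-1}\int_\Omega\beta_p(\nabla w_k)$. For all but countably many $t$, the set $P:=\{w_k\ge t\}$ is polyhedral and $\HH(\pa P\cap\pa\Omega)=0$. Finally $\Leb((P\cap\Omega)\Delta E)\le\delta^{-1}\|w_k-1_E\|_{L^1(\Omega)}$. Take $\delta$ small and then $k$ large.
\end{proof}

\subsection{The cube}
In this subsection $\Omega=(-1,1)^d$ and $\beta_*:=\beta_p(e_1)$. Symmetry and convexity give $\beta_p\ge\beta_*|\cdot|_\infty$. A half-cube shows that $\vp_p\le\beta_*\le1$.

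Call an axis-parallel line through $\Omega$ \emph{empty}, \emph{full} or \emph{mixed} according to whether its intersection with $E$ has length $0$, length $2$, or neither. Let $N_i$ be the number of jumps of $1_E$ inside $\Omega$ along a line parallel to $e_i$. It is a function on $(-1,1)^{d-1}$, and $N_i\,dx'$ is the projection along $e_i$ of the measure $|D_i1_E|=|\nu_E\cdot e_i|\,\HH|_{\pa^*E\cap\Omega}$.

\begin{lem}\label{lem:mixed}
Let $E\in\mathcal R_p$, and suppose that $d=2$ or that $p$ is close enough to one. After a symmetry of the cube, almost every line parallel to $e_1$ is mixed. If $d\ge3$, we may also assume that $E$ contains $\Omega\cap\{x_1<-1/2\}$ and avoids $\{x_1>1/2\}$.
\end{lem}

\begin{proof}
\step{Case I: ($d=2$)} Suppose that in both directions a positive measure set of lines is not mixed. By Fubini's theorem, positive measure sets of empty lines in one direction and of full lines in the other cannot coexist. So for $F=E$ or $F=\Omega\setminus E$, both directions have a positive measure set of lines that are empty for $F$. Note that $\Leb(F)\ge\Leb(E)$.

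Cut $F$ along a generic empty line in each direction. This gives corner pieces $F_1,\dots,F_4$ with $\I(F)=\sum_i\I(F_i)$. Reflect $F_i$ in the two sides of $\Omega$ at its corner. The result $F_i^*$ has area $4\Leb(F_i)$ and total $\beta_p$-perimeter $4\I(F_i)$.

The Wulff shape of the norm $\beta_*|\cdot|_\infty$ is $\{|x|_1\le\beta_*\}$, of area $2\beta_*^2$. Wulff's inequality \cite[Chapter 20]{Maggi} therefore gives $\I(F_i)\ge\beta_*\sqrt{2\Leb(F_i)}$. Hence
\[
\I(E)=\I(F)\ge\beta_*\sum_i\sqrt{2\Leb(F_i)}\ge\beta_*\sqrt{2\Leb(F)}\ge\beta_*\Leb(E).
\]
Equality throughout would require a single non-null piece, of area $2$. By uniqueness in Wulff's inequality, $F_i^*$ would then be a translate of $\{|x|_1\le2\}$. This is impossible, since $F_i^*$ lies in an axis-parallel rectangle with sides shorter than $4$. So $\I(E)>\beta_*\Leb(E)$, contradicting $\vp_p\le\beta_*$.

\step{Case II: ($d\ge3$)} Suppose the last assertion fails for optimizers $E_j$ with parameters $p_j\to1$. We may assume $\frac12|\cdot|\le\beta_{p_j}\le\sqrt d\,|\cdot|$.

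Let $F$ be $E_j$ or its complement, let $x\in F^+$, and put $m(r):=\Leb(F\cap B(x,r))$. Optimality gives $\mathcal I_{p_j}(F)\le\mathcal I_{p_j}(F\setminus B(x,r))+m(r)$. Together with \eqref{eq:reliso}, this yields for almost every small $r$
\[
c\,m(r)^{(d-1)/d}\le\mathcal I_{p_j}(F\cap B(x,r))\le2\sqrt d\,m'(r)+m(r).
\]
The last term can be absorbed when $r$ is small. Integrating, we get
\begin{equation}\label{eq:contdens}
m(r)\ge cr^d\qquad(0<r\le r_1),
\end{equation}
with $c$ and $r_1$ independent of $j$ and $x$.

Along a subsequence, $E_j$ converges in $L^1$ to a set $E$ with $q:=2^{-d}\Leb(E)\in(0,1/2]$. Lower semicontinuity gives $\sum_i\int N_i\le\Leb(E)$. Let $\operatorname{Var}_i$ denote variance in the $i$th coordinate of a uniform point of $\Omega$. By the Efron--Stein inequality,
\[
q(1-q)\le\sum_i\mathbb E\operatorname{Var}_i(1_E)\le\tfrac14\,2^{1-d}\sum_i\int N_i\le q/2.
\]
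So $q=1/2$ and equality holds throughout.

Equality in the Efron--Stein inequality makes $1_E$ a sum of functions of single coordinates. As $1_E$ takes only two values, just one summand is non-constant. It has one jump, because $\sum_i\int N_i=2^{d-1}$. Thus $E$ is a half-cube, say $\{x_1<0\}$. For large $j$, \eqref{eq:contdens} now gives $E_j^+\subset\{x_1<1/2\}$ and $E_j^-\subset\{x_1>-1/2\}$, a contradiction.
\end{proof}

\begin{prop}\label{prop:cube}
Under the hypothesis of Lemma \ref{lem:mixed} on $d$ and $p$, we have $\vp_p=\beta_*$, and $\mathcal R_p$ is as described in Theorem \ref{thm:cube}.
\end{prop}

\begin{proof}
Let $E\in\mathcal R_p$ be positioned as in Lemma \ref{lem:mixed}. Then
\[
2^{d-1}\beta_*\ge\beta_*\Leb(E)\ge\I(E)\ge\beta_*\int N_1\ge2^{d-1}\beta_*.
\]
Hence $\vp_p=\beta_*$, $\Leb(E)=2^{d-1}$, and $N_1=1$ almost everywhere. Also $\beta_p(\nu_E)=\beta_*|\nu_E\cdot e_1|$ almost everywhere on $\pa^*E\cap\Omega$, which forces $|D_i1_E|\le|D_11_E|$ for all $i$. Consequently the functions
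\[
h(x'):=\int_{-1}^11_E(x_1,x')\,dx_1,\qquad g(x'):=\int_{-1}^1x_11_E(x_1,x')\,dx_1
\]
have all partial derivatives bounded by one. We use their Lipschitz representatives.

Almost every section of $E$ is an interval attached to the left or to the right face, and accordingly $g=-h(2-h)/2$ or $g=h(2-h)/2$. For $d\ge3$ it is always the left face. For $d=2$, the function $h$ is $1$-Lipschitz with values in $[0,2]$ and integral $2$, so $0<h<2$ on $(-1,1)$. Then $g$ never vanishes on $(-1,1)$ and has constant sign. After a reflection, the face is again always the left one.

Thus $E=\{x_1<f(x')\}$, where $f:=h-1$ is Lipschitz with integral zero, and $\I(E)=\int\beta_p(1,\nabla f)$. The integrand is at least $\beta_*$, so $f\in\mathcal F_p$. Conversely, each $f\in\mathcal F_p$ gives a set of volume $2^{d-1}$ and energy at most $2^{d-1}\beta_*$, hence an optimizer.
\end{proof}

\section{Isoperimetry up to the boundary}\label{sec:iso}

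We return to general $\Omega$. The main estimate of this section applies to sets that may run along the wall.

\begin{prop}\label{prop:iso}
There is $\alpha\in(0,1)$ such that for all $n,t\ge1$, with probability at least $1-c_1n^d\exp(-c_2t^{(d-1)/d})$, every connected $A\subset V_n$ with $|A|\ge t$ and diameter at most $r_0n$ satisfies
\[
|\pa^nA|\ge\alpha|A|^{(d-1)/d}.
\]
\end{prop}

\subsection{Connections in cones}
If $O$ is open and connected, then $[O]$ is connected in the lattice. Indeed, each set $\mathcal N(y):=\{v\in\Z^d:|v-y|_\infty<1\}$ is lattice-connected, and $\mathcal N(y)\subset\mathcal N(y')$ for $y'$ near $y$. So the lattice component of $[O]$ containing $\mathcal N(y)$ is a locally constant function of $y\in O$.

\begin{lem}\label{lem:conelem}
For $\sigma\in(0,1)$ there are $c(\sigma)>0$ and $t_0$ with the following property. Let $y\in\R^d$, $v\in\mathcal N(y)$ and $|u'|\le2$, let $\ell\ge t_0$ be an integer, and put
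\[
T:=\bigcup_{0<t\le\ell}B(y+tu',\sigma t).
\]
With probability at least $c(\sigma)$, an open path in $[T]$ joins $v$ to $B(y+\ell u',\sigma\ell/2)$.
\end{lem}

\begin{proof}
For integers $t\in[t_0,\ell]$, let $w_t$ be a lattice point nearest to $y+tu'$, and put $s_t:=\lfloor\sigma t/(10\sqrt d)\rfloor$. If the integer $t_0$ is large, then $Q(w_t,4s_t)\subset B(y+tu',\sigma t/2)$, and the pairs $(w_t,s_t)$ satisfy the geometric hypothesis of Lemma \ref{lem:chain}. By Proposition \ref{prop:local} we may also arrange that all the events $\mathcal U(w_t,s_t)$ occur with probability at least $1/2$.

So with probability at least $1/2$, the box $Q(w_{t_0},s_{t_0})$ is joined in $[T]$ to the target ball. This event is increasing. Let $T_0$ be the part of the union defining $T$ with $t\le t_0$. The set $[T_0]$ is lattice-connected, has bounded size, and contains both $v$ and the vertices of $Q(w_{t_0},s_{t_0})$. By Harris' inequality, requiring all its edges to be open costs only a constant factor.
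\end{proof}

\subsection{Good blocks}
Fix a chart $(a,u)$. Put $R:=4\sqrt d/\kappa$ and $M:=\lceil R\rceil+2$. Let $\xi$ be a lattice point nearest to $Ru$, and set
\[
\Xi:=\{\xi,\xi+e_1,\dots,\xi+e_d\}.
\]
For a large integer $K$, define blocks $\mathsf B_z:=Kz+[-K/2,K/2)^d$ for $z\in\Z^d$.

A vertex $x\in V_n$ is \emph{long} if an open path in $V_n\cap Q(x,K)$ joins it to a vertex at $\ell^\infty$-distance $K$. A site $z$ with $Kz\in B(na,5r_0n)$ is \emph{good} if every long $x\in V_n\cap\mathsf B_z$ is joined to each of the blocks $\mathsf B_{z+\zeta}$, $\zeta\in\Xi$, by an open path in $V_n\cap Q(Kz,MK)$. Otherwise it is \emph{bad}. This depends only on the edges in $Q(Kz,MK)$.

\begin{lem}\label{lem:good}
For $K$ large and $n\ge n_0(K)$, each such site is bad with probability at most $c_1K^d\exp(-c_2\sqrt K)$, where $c_1,c_2$ do not depend on $K$.
\end{lem}

\begin{proof}
All points below lie within $O(K)$ of $Kz$. So for $n\ge n_0(K)$, the dilated forms of \eqref{eq:cone} and \eqref{eq:segment} apply to them. Put $\ell:=\lceil\sqrt K\rceil$ and $\dep(y):=\operatorname{dist}(y,\R^d\setminus n\Omega)$. Call a vertex $v$ \emph{deep} if $\dep(v)\ge\kappa\ell/8$. Fix $x\in V_n\cap\mathsf B_z$, and let $D$ be its open cluster in $V_n\cap Q(x,K)$.

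\step{Step I: (Leaving the boundary layer)} We claim that
\begin{equation}\label{eq:escape}
\prob(x\text{ is long and }D\text{ has no deep vertex})\le c_1e^{-c_2\sqrt K}.
\end{equation}
We may assume $x$ is not deep. Let $\pi$ be the orthogonal projection onto $u^\perp$, and put $g(y):=|\pi(y-x)|$.

Let $v\in V_n\cap Q(x,K)$ be non-deep, and suppose $t:=(v-x)\cdot u\ge0$. Choose $y\in n\Omega$ within $\sqrt d$ of $x$. By \eqref{eq:cone},
\[
\kappa t\le\dep(y+tu)\le\kappa\ell/8+g(v)+\sqrt d.
\]
If $t<0$, exchange the roles of $x$ and $v$. In both cases $|v-x|\le2g(v)/\kappa+\ell$. With $J:=\lfloor\kappa K/(40\ell)\rfloor$ we obtain
\begin{equation}\label{eq:shallow}
v\text{ non-deep and }g(v)\le4(J+1)\ell\quad\Longrightarrow\quad|v-x|\le K/2.
\end{equation}

For $j\ge1$ put $O_j:=\{y\in n\Omega:g(y)>4j\ell\}$ and $U_j:=[O_j]$. These sets decrease in $j$, and $x\notin U_j$. Vertices of $U_j$ have $g>4j\ell-\sqrt d$, while vertices of $V_n\setminus U_j$ have $g<4j\ell+\sqrt d$.

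Let $D_j$ be the set of vertices reached from $x$ by open paths in $V_n\cap Q(x,K)$ that use no edge with both endpoints in $U_j$. Let $F_j$ be the event that $D_j$ meets $U_j$ and has no deep vertex. We have $D_j\subset D_{j+1}\subset D$. Stopping a path when it first enters $U_j$ shows $F_{j+1}\subset F_j$. By \eqref{eq:shallow}, the event in \eqref{eq:escape} implies $F_J$.

Let $j<J$, and condition on all edges that do not have both endpoints in $U_j$. This determines $D_j$ and $F_j$. On $F_j$, choose $v\in D_j\cap U_j$ by a fixed rule. It has a neighbor in $V_n\setminus U_j$, so $g(v)\le4j\ell+\sqrt d+1$. By \eqref{eq:shallow}, $|v-x|\le K/2$.

Choose $y\in O_j$ with $|y-v|_\infty<1$. Let $T$ be the cone of Lemma \ref{lem:conelem} with
\[
u':=u+\frac\kappa2\,\frac{\pi(y-x)}{g(y)},\qquad\sigma:=\frac\kappa4.
\]
The ball $B(y+tu',\sigma t)$ lies in $B(y+tu,\kappa t)\subset n\Omega$, and on it $g\ge g(y)+\kappa t/4$. Hence $T\subset O_j$ and $[T]\subset U_j$. So the edges inside $[T]$ are independent of the conditioning. All vertices of $[T]$ are within $3\ell$ of $v$, so $[T]$ lies in $Q(x,K)$ and avoids $U_{j+1}$.

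By Lemma \ref{lem:conelem}, with conditional probability at least $c(\sigma)$ the vertex $v$ is joined in $[T]$ to a vertex of $B(y+\ell u',\sigma\ell/2)$. That vertex is deep and belongs to $D_{j+1}$. Therefore $\prob(F_{j+1})\le(1-c(\sigma))\prob(F_j)$, and \eqref{eq:escape} follows.

\step{Step II: (Reaching the target blocks)} Put $s:=\lfloor\kappa\ell/(80\sqrt d)\rfloor$. By \eqref{eq:escape}, Proposition \ref{prop:local} and a union bound, both of the following hold outside an event of probability $c_1K^de^{-c_2\sqrt K}$:
\begin{itemize}
\item for every long $x\in V_n\cap\mathsf B_z$, the set $D$ contains a deep vertex $w$;
\item $\mathcal U(w',s)$ occurs for all lattice points $w'\in Q(Kz,MK)$.
\end{itemize}
Given such $x$ and $w$, and $\zeta\in\Xi$, put $q:=K(z+\zeta)$. Then $q-w=RKu+b$ with $|b|\le(2\sqrt d+1)K<\kappa RK$. Apply \eqref{eq:segment} to each point of $B(w,\kappa\ell/8)$. It shows that $\dep\ge\kappa\ell/8$ on the whole segment from $w$ to $q$.

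Follow this segment by lattice points $w=w_0,\dots,w_k=q$, each within $\ell^\infty$-distance $1/2$ of it, with $|w_{i+1}-w_i|_\infty\le2$. The boxes $Q(w_i,4s)$ lie in $n\Omega\cap Q(Kz,MK)$. Since $x$ is long, $D$ contains an open path from $w$ inside $Q(w,s)$ of $\ell^\infty$-diameter at least $s$. Lemma \ref{lem:chain} joins this path to $Q(q,s)\subset\mathsf B_{z+\zeta}$. So $z$ is good.
\end{proof}

\subsection{The isoperimetric inequality}

\begin{proof}[Proof of Proposition \ref{prop:iso}]
Let $\mathbb L$ be the graph on $\Z^d$ joining distinct sites at $\ell^\infty$-distance at most $M$. Put $\Delta:=(2M+1)^d$ and $\gamma:=1/(4d\Delta)$. Neither depends on $K$.

\step{Step I: (A Peierls estimate)} At most $(e\Delta)^N$ $\mathbb L$-connected sets of size $N$ contain a given site. Any $\gamma N/2$ sites include $\gamma N/(2(4M+1)^d)$ sites at mutual $\ell^\infty$-distance greater than $2M$, and the states of these are independent.

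By Lemma \ref{lem:good} we can therefore fix $K$ so large that, for each chart and each site $z$, the following has probability at most $e^{-N}$: some $\mathbb L$-connected set of size $N$ containing $z$ has at least $\gamma N/2$ bad sites. Here we consider only sites for which goodness is defined.

Put $N_0:=(t/K^d)^{(d-1)/d}/(2d)$. Outside an event of probability $Cn^de^{-N_0}$, in every chart, every $\mathbb L$-connected set $I$ with $|I|\ge N_0$ has fewer than $\gamma|I|/2$ bad sites. We work outside this event. Enlarging $c_1$, we may assume that $t>(2K+1)^d$ and that $n$ is large.

\step{Step II: (A connected contour)} Let $A$ be as in the statement. All its vertices are long, and $A\subset B(na,3r_0n)$ for some chart. The set $\widehat A:=\{z:\mathsf B_z\cap A\neq\emptyset\}$ is lattice-connected.

Let $S$ be the complement of the infinite $\mathbb L$-component of $\Z^d\setminus\widehat A$. Both $S$ and its complement are $\mathbb L$-connected. Let $I$ be the set of sites of $S$ with an $\mathbb L$-neighbor outside $S$. Then $I\subset\widehat A$.

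We show that $I$ is $\mathbb L$-connected, following \cite{Timar}. Triangles generate the cycles of $\mathbb L$ modulo two: they reduce each edge to a nearest-neighbor path, and each unit plaquette is a sum of two triangles. Suppose $I$ splits into non-empty sets $I_1,I_2$ with no edge between them. Let $\Pi_i$ be the set of edges from $I_i$ to the complement of $S$. A triangle contains an even number of edges of $\Pi_1\cup\Pi_2$ and cannot meet both sets. So every triangle, and hence every cycle, contains an even number of edges of $\Pi_1$. But $S$ and its complement are connected, so some cycle uses exactly one edge of $\Pi_1$ and one of $\Pi_2$. This is a contradiction.

\step{Step III: (Counting exits into the domain)} Let $\per(S):=\sum_i|S\,\Delta\,(S+e_i)|$ be the number of nearest-neighbor boundary edges of $S$. By the lattice isoperimetric inequality,
\[
|I|\ge\frac{\per(S)}{2d}\ge\frac1{2d}\left(\frac{|A|}{K^d}\right)^{(d-1)/d}\ge N_0.
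\]
Also $|I|\le\Delta\per(S)$, because each site of $I$ is within $\ell^\infty$-distance $M$ of the inner endpoint of such an edge.

Let $I^+$ be the set of $z\in S$ such that $z+\zeta\notin S$ for some $\zeta\in\Xi$. Then $I^+\subset I$. As $S$ is finite, $|S\,\Delta\,(S+\zeta)|=2|(S+\zeta)\setminus S|\le2|I^+|$ for each $\zeta\in\Xi$. Thus
\[
|S\,\Delta\,(S+e_i)|=|(S+\xi)\,\Delta\,(S+\xi+e_i)|\le4|I^+|,
\]
and so $|I^+|\ge\gamma|I|$. By Step I, at least $\gamma|I|/2$ sites of $I^+$ are good.

For each such $z$, an open path in $V_n\cap Q(Kz,MK)$ joins $A$ to a block disjoint from $A$. This path contains an edge of $\pa^nA$. Each edge lies in at most $\Delta$ of these boxes, so $|\pa^nA|\ge\gamma|I|/(2\Delta)$. The proposition follows.
\end{proof}

\subsection{Growth of almost minimal sets}
Proposition \ref{prop:iso} concerns connected sets only. We therefore grow balls in the intrinsic metric.

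\begin{lem}\label{lem:growth}
Let $\Lambda\ge1$, $\rho:=\min\{r_0/2,\alpha/(6\Lambda)\}$ and $c_*:=(\alpha/(16d^2))^d$. Assume the conclusion of Proposition \ref{prop:iso} for an integer $t$. Suppose $F\subset V_n$ satisfies
\begin{equation}\label{eq:almost}
|\pa^nF|\le|\pa^n(F\setminus A)|+\Lambda|A|/n\qquad\text{for all }A\subset F.
\end{equation}
If $x$ lies in a component of $F$ with at least $t$ vertices, then
\[
|F\cap Q(x,j)|\ge c_*(j-t)^d\qquad\text{for all integers }t\le j\le\rho n.
\]
Moreover, each component $A$ of $F$ with $\pa^nA\ne\emptyset$ has at least $n/\Lambda$ vertices.
\end{lem}

\begin{proof}
Let $e(A)$ count the open edges from $A$ to $F\setminus A$. We have
\[
|\pa^nA|+|\pa^n(F\setminus A)|=|\pa^nF|+2e(A).
\]
So \eqref{eq:almost} says that $|\pa^nA|\le2e(A)+\Lambda|A|/n$. A component has $e(A)=0$, which proves the last assertion.

Let $A_j$ be the ball of radius $j$ about $x$ in the open subgraph induced by $F$, and put $m_j:=|A_j|$. For $t\le j\le\rho n$, the set $A_j$ is connected, has at least $t$ vertices, and has diameter at most $r_0n$. Furthermore $e(A_j)\le2d(m_{j+1}-m_j)$ and $m_j^{1/d}\le2j+1\le3\rho n$. Hence
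\[
\alpha m_j^{(d-1)/d}\le|\pa^nA_j|\le4d(m_{j+1}-m_j)+\tfrac\alpha2m_j^{(d-1)/d}.
\]
Since $(1+s)^{1/d}\ge1+s/(2d)$ for $s\in[0,1]$, we get $m_{j+1}^{1/d}\ge m_j^{1/d}+\alpha/(16d^2)$. Sum over $j$.
\end{proof}

\section{Continuous to discrete: upper bounds}\label{sec:upper}

\begin{prop}\label{prop:upper}
Let $P$ be polyhedral with $\HH(\pa P\cap\pa\Omega)=0$, and let $\e>0$. With probability at least $1-c_1\exp(-c_2n^{d-1})$ there is $S\subset V_n$ such that
\[
|S\,\Delta\,(V_n\cap nP)|\le\e n^d,\qquad|\pa^nS|\le(\I(P)+\e)n^{d-1}.
\]
\end{prop}

\begin{proof}
\step{Step I: (Covering the faces)} Fix $\delta>0$. Tile the parts of the faces of $P$ inside $\Omega$ by small $(d-1)$-cubes, discard those near the edges of the faces or near $\pa\Omega$, and shrink the rest slightly. This gives finitely many disjoint oriented cubes $Z_i\subset\Omega$, of total volume less than $\delta$, with $P\cap Z_i=H_{Z_i}\cap Z_i$, such that the compact set
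\[
Y:=(\pa P\cap\overline\Omega)\setminus\bigcup_iZ_i^\circ
\]
has $\HH(Y)<\delta$. Let $S$ agree in each $nZ_i$ with a minimizer for $\tau_n(Z_i)$, and with $nP$ elsewhere in $V_n$. The first inequality holds for large $n$ if $\delta<\e$.

\step{Step II: (Counting edges)} By Theorem \ref{thm:norm}, with the required probability, at most $(\I(P)+\delta)n^{d-1}$ edges of $\pa^nS$ have both endpoints in one of the cubes $nZ_i$.

At both endpoints of any other edge of $\pa^nS$, the set $S$ agrees with $nP$. Such an edge therefore meets $n\pa P$, and it does so at distance $o(n)$ from $nY$. Since $\pa P$ lies in finitely many hyperplanes, the number of these edges is at most $(C\HH(Y)+o(1))n^{d-1}$, with $C$ depending only on $d$. Take $\delta$ small.
\end{proof}

\section{Discrete to continuous: lower bounds}\label{sec:lower}

\subsection{Regular sequences}\label{sec:regular}
We reduce the probability estimates to a deterministic statement. Call a closed axis-parallel cube \emph{rational} if its vertices are rational. Fix a countable dense family $\mathcal Z$ of oriented cubes. Fix also polyhedral sets $P_j$ given by Lemma \ref{lem:exist} with $\e=1/j$. For rational $\e,\eta\in(0,1)$, consider the following events, each indexed by $n$.
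\begin{enumerate}
\item[(E1)] The conclusion of Proposition \ref{prop:iso} holds with $t=\lceil\eta n\rceil$, and every finite open cluster of $\Z^d$ meeting $V_n$ has fewer than $\eta n$ vertices.
\item[(E2)] For a given rational cube $Q\subset\Omega$, the conclusions of Lemma \ref{lem:robust} hold with parameter $\e$.
\item[(E3)] For a given $Z\in\mathcal Z$, of side $r$ and normal $\nu$, we have $\tau_n(Z)\ge(\beta_p(\nu)-\e)(rn)^{d-1}$.
\item[(E4)] For a given $j$, the conclusion of Proposition \ref{prop:upper} holds for $P_j$ and $\e$.
\end{enumerate}
The list is countable; enumerate it as $\mathcal E_1^n,\mathcal E_2^n,\dots$. By the results quoted in it, Theorem \ref{thm:norm} and Proposition \ref{prop:KZ}, each member fails with probability at most $c_1\exp(-c_2n^{(d-1)/d})$. The constants depend on the member.

A sequence $(n_k,\omega_k)$ of integers and configurations is \emph{regular} if $n_k\to\infty$ and, for each $i$, we have $\omega_k\in\mathcal E_i^{n_k}$ for all large $k$. We consider only configurations with a unique infinite cluster.

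Suppose a property of $(n,\omega)$ holds eventually along every regular sequence. Then for some $k$ it holds on $\mathcal E_1^n\cap\dots\cap\mathcal E_k^n$ for all $n\ge k$. Otherwise, choosing one counterexample for each $k$ would produce a regular sequence along which it always fails. Hence
\begin{equation}\label{eq:transfer}
\prob(\text{the property fails at }n)\le c_1\exp(-c_2n^{(d-1)/d}).
\end{equation}

We now fix a regular sequence and drop the index $k$. For $A\subset V_n$ define
\[
\mu_A:=n^{-d}\sum_{x\in A}\delta_{x/n},\qquad\lambda_A:=n^{1-d}\sum_{e\in\pa^nA}\delta_{e/n}.
\]
Convergence of measures is weak convergence. Every limit point of $\mu_A$ is dominated by $1_\Omega\,dx$. The large clusters supplied by (E2) lie in $\cluster$ by (E1). So (E2) gives
\begin{equation}\label{eq:density}
\mu_{\cluster\cap V_n}\to\theta_p1_\Omega\,dx.
\end{equation}

\subsection{Extracting sets of finite perimeter}

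\begin{lem}\label{lem:compact}
Let $A=A_k\subset\cluster\cap V_n$ satisfy $|\pa^nA|=O(n^{d-1})$. Along a subsequence, $\mu_A\to\theta_p1_E\,dx$ and $\lambda_A\to\lambda$, where $E\subset\Omega$ has perimeter at most $C\lambda(\Omega)$ in $\Omega$. If $Q\subset\Omega$ is a rational cube with $0<\Leb(E\cap Q)<\Leb(Q)$, then $\lambda(Q)>0$.
\end{lem}

\begin{proof}
\step{Step I: (Cubes with little boundary are almost pure)} By \eqref{eq:density}, we may pass to a subsequence with $\lambda_A\to\lambda$ and $\mu_A\to\theta_pf\,dx$, where $0\le f\le1_\Omega$. Write $f_Q$ for the mean of $f$ over $Q$. Let $\chi$ be as in Lemma \ref{lem:robust}. For a rational cube $Q\subset\Omega$ of side $r$ and rational $\e\in(0,1/2)$, we claim that
\begin{equation}\label{eq:pure}
\lambda(Q)<\chi(\e)r^{d-1}\quad\Longrightarrow\quad f_Q\le\e\ \text{ or }\ f_Q\ge1-\e.
\end{equation}
Indeed, for large $k$ at most $\chi(\e)(rn)^{d-1}$ edges of $\pa^nA$ lie in $nQ$. Close them. By (E2), $nQ$ still contains a cluster with at least $(1-\e)\theta_p(rn)^d$ vertices. By (E1) it lies in $\cluster$, and it is either contained in $A$ or disjoint from $A$. Passing to the limit and using \eqref{eq:density} proves \eqref{eq:pure}.

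\step{Step II: (The limit is a set)} For almost every $x\in\Omega$, the dyadic cubes $Q\ni x$ of side $r\to0$ satisfy $f_Q\to f(x)$ and $\lambda(Q)=O(r^d)$. So \eqref{eq:pure} applies to them for every $\e$, and $f(x)\in\{0,1\}$. Write $f=1_E$. The last assertion of the lemma also follows from \eqref{eq:pure}.

\step{Step III: (Bounding the perimeter)} Let $E_r$ be the union of the dyadic cubes of side $r$ with $f_Q>1/2$. Then $E_r\to E$ in $L^1$. Let $3Q$ be the cube concentric with $Q$ and three times as wide.

Suppose a face of $Q\subset E_r$ lies on $\pa E_r$, and $3Q\subset\Omega$. Then both $f_{3Q}$ and $1-f_{3Q}$ are at least $3^{-d}/2$. By \eqref{eq:pure} with $\e=3^{-d-1}$, we get $\lambda(3Q)\ge cr^{d-1}$. The cubes $3Q$ have bounded overlap. So in any open set compactly contained in $\Omega$, the perimeter of $E_r$ is at most $C\lambda(\Omega)$ for small $r$. Lower semicontinuity finishes the proof.
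\end{proof}

\subsection{Interlude: the other clusters are small}

\begin{lem}\label{lem:giant}
We have $\mu_{\giant}\to\theta_p1_\Omega\,dx$, and the largest cluster of $V_n$ other than $\giant$ has $o(n)$ vertices.
\end{lem}

\begin{proof}
Fix a rational $\eta<\rho/2$, where $\rho$ is given by Lemma \ref{lem:growth} with $\Lambda=1$. For each large $k$, choose any cluster $D$ of $V_n$ with at least $\eta n$ vertices. One exists by (E2), and $D\subset\cluster$ by (E1).

Since $\pa^nD=\emptyset$, the set $D$ satisfies \eqref{eq:almost}. Hence $|D|\ge cn^d$. Every limit set given by Lemma \ref{lem:compact} thus has positive volume and zero perimeter in $\Omega$. As $\Omega$ is connected, this set is $\Omega$. By \eqref{eq:density}, $D$ contains all but $o(n^d)$ vertices of $\cluster\cap V_n$. So $D=\giant$ eventually, however $D$ was chosen.
\end{proof}

\subsection{The surface energy of a limit}

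\begin{lem}\label{lem:liminf}
In Lemma \ref{lem:compact}, suppose also that $A\subset\giant$. Then $\lambda(\Omega)\ge\I(E)$.
\end{lem}

\begin{proof}
\step{Step I: (One cube)} Let $Z\in\mathcal Z$ lie in $\Omega$, with side $r$ and normal $\nu$. Form $A'$ by adding to $A$ every cluster of $V_n$, other than $\giant$, that is contained in $nH_Z$. Then $\pa^nA'=\pa^nA$.

By Lemma \ref{lem:giant}, the vertices of $V_n\setminus\giant$ at which $A'$ and $nH_Z$ differ are within $o(n)$ of $n\pa H_Z$. Consequently
\[
n^{-d}|(A'\,\Delta\,nH_Z)\cap nZ|\to\theta_p\Leb((E\,\Delta\,H_Z)\cap Z).
\]
Apply Lemma \ref{lem:glue} to $A'$, and use (E3) and the fact that $Z$ is closed. For every $\delta\in(0,1/4)$ we obtain
\begin{equation}\label{eq:onecube}
\lambda(Z)\ge(\beta_p(\nu)-C\delta)r^{d-1}-\frac C{\delta r}\Leb((E\,\Delta\,H_Z)\cap Z).
\end{equation}
Approximating from inside by members of $\mathcal Z$ extends \eqref{eq:onecube} to every oriented cube in $\Omega$.

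\step{Step II: (Blow-up)} Let $x\in\pa^*E\cap\Omega$ and $\nu:=\nu_E(x)$. By De Giorgi's theorem, $(E-x)/s$ converges in $L^1_{\rm loc}$ to $\{y:y\cdot\nu\le0\}$ as $s\to0$. Moreover $\HH(\pa^*E\cap B(x,s))\sim\varpi s^{d-1}$, where $\varpi$ is the volume of the unit $(d-1)$-ball.

Choose finitely many disjoint oriented cubes $Z_i\subset B(0,1)$, with normal $\nu$ and centers on $\nu^\perp$, that cover all but a fraction $\delta$ of $\nu^\perp\cap B(0,1)$. Apply \eqref{eq:onecube} to the cubes $x+sZ_i$. The last term is $o(s^{d-1})$ for each of them. Summing, and letting first $s\to0$ and then $\delta\to0$, we find
\[
\liminf_{s\to0}\frac{\lambda(B(x,s))}{\HH(\pa^*E\cap B(x,s))}\ge\beta_p(\nu_E(x)).
\]
The Besicovitch differentiation theorem gives $\lambda(\Omega)\ge\I(E)$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{prop}\label{prop:main}
Along a regular sequence, $n\Phi_n\to\vp_p/\theta_p$. For any choice of $G=G_k\in\mathcal G_n$, there are $E\in\mathcal R_p$ and a subsequence along which all four quantities in \eqref{eq:four} tend to zero.
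\end{prop}

\begin{proof}
\step{Step I: (The upper bound)} For $A\subset\giant$ put $\mathsf v_n(A):=\min\{|A|,|\giant\setminus A|\}$. By definition,
\begin{equation}\label{eq:chee}
|\pa^nA|\ge\Phi_n\mathsf v_n(A),
\end{equation}
with equality for $G$ and for $\giant\setminus G$.

Take $S$ from (E4) and let $A:=S\cap\giant$. Then $\pa^nA\subset\pa^nS$. Lemma \ref{lem:giant} gives $\mathsf v_n(A)\ge(\theta_p\mathsf v(P_j)-\e-o(1))n^d$. Letting $\e\to0$ and then $j\to\infty$, we get
\begin{equation}\label{eq:limsup}
\limsup n\Phi_n\le\vp_p/\theta_p.
\end{equation}
In particular $|\pa^nG|=O(n^{d-1})$. By Lemmas \ref{lem:compact} and \ref{lem:giant}, we may pass to a subsequence along which $n\Phi_n$ converges and
\[
\mu_G\to\theta_p1_E\,dx,\qquad\mu_{\giant\setminus G}\to\theta_p1_{\Omega\setminus E}\,dx,\qquad\lambda_G\to\lambda.
\]
Clearly $\Leb(E)\le\Leb(\Omega)/2$.

\step{Step II: (Both phases are thick)} Put $\Lambda:=\vp_p/\theta_p+1$, and let $F$ be $G$ or $\giant\setminus G$. Removing $A$ from $F$ changes $\mathsf v_n$ by at most $|A|$. So \eqref{eq:chee} gives
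\[
|\pa^n(F\setminus A)|\ge\Phi_n(\mathsf v_n(F)-|A|)=|\pa^nF|-\Phi_n|A|.
\]
Thus $F$ satisfies \eqref{eq:almost} for large $k$. Every component of $F$ has non-empty boundary, because $\giant$ is connected. By Lemma \ref{lem:growth}, every component therefore has at least $n/\Lambda$ vertices.

The growth estimate now applies at every vertex of $F$, with $t=\lceil\eta n\rceil$ for any rational $\eta<1/\Lambda$. Pass to the limit and let $\eta\to0$. Every limit point $x$ of points of $n^{-1}G$ satisfies
\begin{equation}\label{eq:thick}
\theta_p\Leb(E\cap Q(x,r))\ge c_*r^d\qquad(0<r<\rho).
\end{equation}
In particular $x\in E^+$ and $\Leb(E)>0$. Conversely, weak convergence shows that each point of $E^+$ is a limit of points of $n^{-1}G$.

Hence $\Haus(n^{-1}G,E^+)\to0$, and \eqref{eq:thick} holds at all points of $E^+$. The same reasoning applies to $\giant\setminus G$, $\Omega\setminus E$ and $E^-$.

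\step{Step III: (Identifying the limit)} By Lemma \ref{lem:liminf} and \eqref{eq:limsup},
\[
\vp_p\Leb(E)\le\I(E)\le\lambda(\Omega)\le\lim n^{1-d}\Phi_n|G|=\theta_p\Leb(E)\lim n\Phi_n\le\vp_p\Leb(E).
\]
So $E\in\mathcal R_p$ and $\lim n\Phi_n=\vp_p/\theta_p$. Subsequences of regular sequences are regular, so $n\Phi_n$ converges along the whole sequence.

\step{Step IV: (The interface)} Put $\Sigma:=E^+\cap E^-$. It is non-empty, since $\overline\Omega=E^+\cup E^-$ is connected. At points of $\Sigma$, both $E$ and $\Omega\setminus E$ have positive lower density by \eqref{eq:thick}. So $\Leb(\Sigma)=0$ by Lebesgue's density theorem. It follows that $\Leb(E\,\Delta\,E^+)=0$ and that $\pa E^+\subset\Sigma\cup\pa\Omega$ is null. Weak convergence then gives
\[
|G\,\Delta\,(\giant\cap nE^+)|=|G\setminus nE^+|+|(\giant\setminus G)\cap nE^+|=o(n^d).
\]

By Step II, all limit points of $n^{-1}\pa^nG$ lie in $\Sigma$. Conversely, let $x\in\Sigma\cap\Omega$. By Lemma \ref{lem:compact}, $\lambda$ charges every small rational cube with $x$ in its interior. So $x$ is a limit of points of $n^{-1}\pa^nG$.

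It remains to see that $\Sigma\cap\Omega$ is dense in $\Sigma$. Let $x\in\Sigma\cap\pa\Omega$, take a chart $(a,u)$ with $x\in B(a,r_0)$, and let $r$ be small. The set $\Omega\cap B(x,r)$ contains a point of $E^+$ and a point of $E^-$. By \eqref{eq:segment}, the segments from these two points to $x+ru/\kappa$ lie in $\Omega$. Their union is connected and meets both of the closed sets $E^\pm$, which cover it. It therefore contains a point of $\Sigma\cap\Omega$, within $r/\kappa$ of $x$. Hence $\Haus(n^{-1}\pa^nG,\Sigma)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
If the conclusion failed infinitely often along a regular sequence, the offending optimizers would contradict Proposition \ref{prop:main}. Apply \eqref{eq:transfer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:asym}]
Lemma \ref{lem:exist} gives $\vp_p\in(0,\infty)$. Proposition \ref{prop:main} and \eqref{eq:transfer} give \eqref{eq:upperdev}. Almost sure convergence follows by Borel--Cantelli.

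To prove \eqref{eq:lowerdev}, fix $y\in\Omega$ and a small $\eta>0$. Let $x_n$ be a lattice point nearest to $ny$. Put $m:=\lceil(2n/(\e\theta_p))^{1/d}\rceil$ and $Q:=Q(x_n,m)$. By Lemma \ref{lem:giant}, \eqref{eq:transfer} and the ergodic theorem, the following hold with probability at least $1/2$ for large $n$:
\begin{itemize}
\item $|\giant|\ge cn^d$, and all other clusters of $V_n$ have fewer than $\eta n$ vertices;
\item $|\cluster\cap Q|\ge\theta_pm^d$.
\end{itemize}
On this event $\cluster\cap Q\subset\giant$, because $Q$ is at distance more than $\eta n$ from $n\pa\Omega$.

Now modify the configuration. Open all edges within each of the two layers $\{|v-x_n|_\infty=m\}$ and $\{|v-x_n|_\infty=m+1\}$. Open one fixed edge between the layers, and close all other edges between them.

Each layer is connected, so no connection is lost, either in $V_n$ or in $\Z^d$. Clusters of $V_n$ that meet the layers merge with the old giant component, and the other clusters are unchanged. So the new giant component contains the old one. Its intersection $A$ with $Q$ has $|\pa^nA|=1$ and $2n/\e\le|A|=O(n)$. Hence $n\Phi_n\le\e/2$ in the new configuration.

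The modification imposes a fixed pattern on $O(m^{d-1})$ fixed edges. The modified configurations therefore have total probability at least $\frac12\min\{p,1-p\}^{Cm^{d-1}}$, which gives \eqref{eq:lowerdev}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cube}]
Combine Theorem \ref{thm:asym} with Proposition \ref{prop:cube}.
\end{proof}

\appendix
\section{Percolation inputs}\label{sec:app}

The results quoted here hold for all $d\ge2$ and $p\in(p_c(d),1)$. For $d\ge3$ they rely on the theorem of Grimmett and Marstrand \cite{GM}.

For $w\in\Z^d$ and an integer $s\ge1$, let $\mathcal U(w,s)$ be the event that both of the following hold:
\begin{enumerate}
\item[(a)] an open path in $Q(w,3s)$ joins $Q(w,s)$ to the boundary of $Q(w,3s)$;
\item[(b)] any two open paths in $Q(w,4s)$ of $\ell^\infty$-diameter at least $s$ are joined by an open path in $Q(w,4s)$.
\end{enumerate}
The following is due to Pisztora \cite{Pisz} for $d\ge3$. For $d=2$ see \cite{PP,CM}, and for a unified account see \cite[Section 2]{AP}.

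\begin{prop}\label{prop:local}
We have $\prob(\mathcal U(w,s))\ge1-c_1e^{-c_2s}$. Moreover, for each $\e>0$, with probability at least $1-c_1\exp(-c_2m^{d-1})$ the configuration restricted to $\{1,\dots,m\}^d$ has a cluster with at least $(1-\e)\theta_pm^d$ vertices.
\end{prop}

The next bound is due to Kesten and Zhang \cite{KZ}; see \cite[Theorem 8.65]{Grimmett}.

\begin{prop}\label{prop:KZ}
The probability that the open cluster of the origin is finite and has at least $t$ vertices is at most $c_1\exp(-c_2t^{(d-1)/d})$.
\end{prop}

We close with two consequences of Proposition \ref{prop:local}.

\begin{lem}\label{lem:chain}
Suppose $|w_{i+1}-w_i|_\infty\le s_i\le s_{i+1}\le2s_i$ for $0\le i<k$, and that all the events $\mathcal U(w_i,s_i)$ occur. Then every open path in $Q(w_0,4s_0)$ of $\ell^\infty$-diameter at least $s_0$ is joined to $Q(w_k,s_k)$ by an open path in $\bigcup_iQ(w_i,4s_i)$.
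\end{lem}

\begin{proof}
Let $\gamma_i$ be a path given by (a) for $(w_i,s_i)$. It lies in $Q(w_{i+1},4s_{i+1})$ and has $\ell^\infty$-diameter at least $2s_i\ge s_{i+1}$. So (b) joins it to $\gamma_{i+1}$. Likewise (b) joins the given path to $\gamma_0$.
\end{proof}

\begin{lem}\label{lem:robust}
For $\e\in(0,1)$ there is $\chi(\e)>0$, depending only on $d$, $p$ and $\e$, with the following property. For every axis-parallel cube $Q$ of side $r$, with probability at least $1-c_1\exp(-c_2n^{d-1})$:
\begin{enumerate}
\item after closing any set of at most $\chi(\e)(rn)^{d-1}$ edges, the configuration in $nQ$ still has a cluster with at least $(1-\e)\theta_p(rn)^d$ vertices;
\item $|\cluster\cap nQ|\le(1+\e)\theta_p(rn)^d$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $p\mapsto\theta_p$ is continuous above $p_c$ \cite[Theorem 8.8]{Grimmett}. Choose $p'\in(p_c,p)$ with $\theta_{p'}>(1-\e/2)\theta_p$. Let $\mathcal A$ be the increasing event that $nQ$ has a cluster with at least $(1-\e)\theta_p(rn)^d$ vertices. By Proposition \ref{prop:local}, $\mathbb P_{p'}(\mathcal A^c)\le C\exp(-c(rn)^{d-1})$ for large $n$, with $c$ independent of $Q$.

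The sprinkling inequality of Aizenman, Chayes, Chayes, Fr\"ohlich and Russo \cite{ACCFR}, \cite[Theorem 2.45]{Grimmett} states that
\[
\prob(\mathcal A\text{ fails after closing some set of at most }j\text{ edges})\le\left(\frac p{p-p'}\right)^j\mathbb P_{p'}(\mathcal A^c).
\]
Taking $j=\lfloor\chi(rn)^{d-1}\rfloor$ with $\chi$ small proves (1).

For (2), choose an integer $L$ such that the origin is joined to the boundary of $Q(0,L)$ with probability at most $(1+\e/2)\theta_p$. The translates of this event are independent within each residue class modulo $2L+1$, and they occur at all vertices of $\cluster$. Apply Hoeffding's inequality in each class.
\end{proof}

\end{document}
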